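\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Res}{\mathcal{R}}

\newtheorem{lmm}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\title{Finite-time blow-up and vanishing of the Jacobian\\
in radial polyconvex elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
\noindent
We show that the Jacobian of a smooth radial motion of an elastic ball can
leave the interval $(0,\infty)$ in finite time, through either end, with no
earlier singularity. It can become infinite when the leading term of the
stored energy at large strain is $(\det F)^2$, as in the compressible
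neo-Hookean and Ciarlet--Geymonat materials. It can reach zero although the
energy blows up like an arbitrarily high power of $1/\det F$. The first result
rests on a new smooth self-similar solution, which also shows that the
three-dimensional Chaplygin gas can form a vacuum from smooth data.

\begin{center}
Mathematics Subject Classification: 35L72, 35B44, 35C06, 74B20, 74H35
\end{center}

\section{Introduction}

A radial motion $y(x,t)=w(R,t)\,x/R$, $R=|x|$, of an isotropic hyperelastic
body in $\RR^3$ obeys
\begin{equation}\label{RAD}
w_{tt}=\frac1{R^2}\,\partial_R\big(R^2\Phi_{,1}\big)-\frac2R\,\Phi_{,2}.
\end{equation}
Here $W(F)=\Phi(v_1,v_2,v_3)$ is the stored energy as a function of the
principal stretches, and its derivatives $\Phi_{,i}$ are evaluated at
$(w_R,w/R,w/R)$. The body occupies the unit ball $\B$, and $y=\lambda x$ on
$\partial\B$. The model makes sense where
\begin{equation}\label{JAC}
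0<\det\nabla y=w_R\,(w/R)^2<\infty .
\end{equation}
Realistic energies are built to enforce \eqref{JAC}. Typical examples are the
polyconvex \cite{Ball} functions
\begin{equation}\label{OGD}
\Phi=\sum_i\varphi(v_i)+\sum_{i<j}g(v_iv_j)+h(v_1v_2v_3),
\end{equation}
with $\varphi,g,h$ convex and $h$ infinite at $0$ and superlinear at infinity.

For energies of this form, Miroshnikov and Tzavaras \cite{MT} devised a
variational time discretization of \eqref{RAD} that dissipates energy and keeps
the Jacobian positive at every step. Their pointwise positivity comes with no
bound that is uniform in the time step. Behind this lies a question about the
equation itself: does the exact evolution keep the Jacobian of a smooth motion
away from $0$ and $\infty$?

There are reasons to think so. In smooth plane longitudinal motions of the
standard materials, the Riemann invariants confine the strain to a compact set.
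The homogeneous collapse $y=-tx$, $t<0$, solves \eqref{RAD}, but the blow-up of
$h$ makes its wave speed non-integrable in time, so it cannot be cut off in
space. The singularities known to form from small radial data are of shock
type, with second derivatives of $y$ becoming infinite \cite{John}. The
cavitating motions of \cite{PS,MT2} are weak solutions which branch off from a
homogeneous state that itself remains a classical solution. Sideris \cite{Sid}
found bodies that collapse as a whole, for special scale-invariant energies and
with a free boundary.

We prove that the answer is no, at both ends. For every $\lambda>0$ we construct
solutions of \eqref{RAD} that equal $\lambda x$ outside an arbitrarily small
ball, are $C^\infty$ on $\overline\B\times[0,T]$ except at the single point
$(0,T)$, and satisfy
\begin{equation}\label{RATE}
\det\nabla y(x,t)\asymp\big(|x|+(T-t)^b\big)^{-3\mu/b},\qquad b>0 .
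\end{equation}
The symbol $\asymp$ means that the ratio of the two sides lies between positive
constants. There are two cases.
\begin{itemize}
\item[(a)] \emph{Infinite dilatation} (Theorem \ref{DIL}). If the leading term
of $W$ at large strain is a multiple of $(\det F)^2$, then \eqref{RATE} holds
with $0.155<\mu<0.177$ and $b=1-2\mu$. This covers the materials \cite{CG}
\begin{equation}\label{CGE}
W=a_1|F|^2+a_2|\cof F|^2+a_3(\det F)^2-a_4\log\det F,
\qquad a_1,a_3,a_4>0,\ a_2\ge0 .
\end{equation}
\item[(b)] \emph{Vanishing Jacobian} (Theorem \ref{VAN}). If the leading term of
$W$ under strong compression is a multiple of $(\det F)^{1-\gamma}$, with
$\gamma>1$ outside a countable set, then \eqref{RATE} holds with some $\mu<0$.
\end{itemize}
To our knowledge, neither kind of singularity has been obtained before for an
elastic solid with fixed boundary.

Near the singular point the solid behaves like a fluid with pressure
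$\rho^\gamma/\gamma$, where $\gamma=-1$ in case (a). The closest earlier work is
therefore the construction of smooth implosions of a gas, $\gamma>1$, by Merle,
Rapha\"el, Rodnianski and Szeftel \cite{M1,M2}, and its extensions
\cite{BCG,CGSS}. In case (b) we use their self-similar profiles. In case (a) the
fluid is a Chaplygin gas under tension, to which those results do not apply, and
we construct the profile (Theorem \ref{PROF}). The idea of shooting between two
consecutive resonances of a sonic point, with Taylor polynomials as barriers, is
taken from \cite{M1,BCG}. For our equation it can be carried out without
computer assistance.

To pass from the fluid to the solid (Theorem \ref{PERS}) we follow the plan of
\cite{M2,BCG}: damping of high derivatives, finitely many unstable modes, and
Brouwer's theorem. The elastic terms decay near the singularity, but they are
quasilinear and of top order. We handle them by writing \eqref{RAD} as a scalar
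wave equation in five dimensions and commuting with its own spatial operator.

The article is arranged in the following way. Section \ref{secprel} contains the
reformulation and the hypotheses. Section \ref{secprof} provides the
self-similar motions. Section \ref{secest} estimates their perturbations inside
a backward cone, and Section \ref{secout} treats the region outside it. The main
theorems are stated and proved in Section \ref{secmain}.

\section{Preliminaries}\label{secprel}

\subsection{Radial motions as waves in five dimensions}

Put $z=w/R$ and $u=w_R=z+Rz_R$. Equation \eqref{RAD} becomes
\[
z_{tt}=\Phi_{,11}\Big(z_{RR}+\frac2Rz_R\Big)+\frac2R\,\Phi_{,12}\,z_R
+\frac2{R^2}(\Phi_{,1}-\Phi_{,2}).
\]
Regard $z$ as a radial function on $\RR^5$ and write $D=x\cdot\nabla$, so that
$u=z+Dz$. Then
\begin{equation}\label{WAVE}
z_{tt}=A(u,z)\,\Delta z+N(u,z)\,|\nabla z|^2,
\end{equation}
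where
\[
A=\Phi_{,11},\qquad
N=2\,\frac{(\Phi_{,12}-\Phi_{,11})(u-z)+\Phi_{,1}-\Phi_{,2}}{(u-z)^2}.
\]
By the symmetry of $\Phi$, the numerator vanishes to second order at $u=z$.
Hence $A$ and $N$ are smooth on $(0,\infty)^2$ and depend continuously on $\Phi$
in $C^\infty_{loc}$. A smooth radial function is a smooth function of $R^2$, so
a smooth radial solution of \eqref{WAVE} with $u,z>0$ gives a smooth motion
$y=zx$ in $\RR^3$. For this motion $\nabla y(0,t)=z(0,t)\,\mathbf I$.

\subsection{The stored energy}

For $\gamma=-1$ or $\gamma>1$ let
\[
\Phi^0(v)=\frac{(v_1v_2v_3)^{1-\gamma}}{\gamma(\gamma-1)} .
\]
For this energy, \eqref{RAD} is the Lagrangian form of the radial Euler
equations with density $\rho=1/\det\nabla y$ and pressure $\rho^\gamma/\gamma$.
Our hypotheses are:
\begin{itemize}
\item[(A1)] $\Phi\in C^\infty((0,\infty)^3)$ is symmetric and $\Phi_{,11}>0$.
\item[(A2)] There are $\kappa,\theta_0>0$ such that
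$\Lambda^{3(\gamma-1)}\Phi(\Lambda v)-\kappa\Phi^0(v)$ and each of its
$v$-derivatives are, locally uniformly in $v$,
\[
O(\Lambda^{-\theta_0})\ \text{ as }\Lambda\to\infty\quad(\text{if }\gamma=-1),
\qquad
O(\Lambda^{\theta_0})\ \text{ as }\Lambda\to0\quad(\text{if }\gamma>1).
\]
\end{itemize}
After rescaling time we may take $\kappa=1$. The energy \eqref{CGE} satisfies
these hypotheses with $\gamma=-1$. The energy \eqref{OGD} with
\begin{equation}\label{EX}
\varphi(v)=v^p,\qquad g(v)=v^q,\qquad h(\delta)=\delta^2+\delta^{-s},
\qquad p,q\ge1,\ s>0,
\end{equation}
satisfies them with $\gamma=1+s$, and also with $\gamma=-1$ if $p<6$ and $q<3$.

Let $\mu$ and $b$ satisfy
\begin{equation}\label{EXPO}
b=1+\tfrac12(3\gamma-1)\mu>0,\qquad \gamma\mu<0,\qquad \mu<b .
\end{equation}
For $0<\sigma\le1$ put $\Phi^\sigma(v)=\Lambda^{3(\gamma-1)}\Phi(\Lambda v)$ with
$\Lambda=\sigma^{-\mu}$, and let $A^\sigma,N^\sigma$, $0\le\sigma\le1$, be the
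coefficients that correspond to $\Phi^\sigma$. If $z$ solves \eqref{WAVE}, then
\begin{equation}\label{SCAL}
z^\sigma(x,t)=\sigma^\mu z(\sigma^bx,\sigma t)
\end{equation}
solves the equation with coefficients $A^\sigma,N^\sigma$. Let
$\theta=|\mu|\theta_0$. By (A2), and since
$\sigma\partial_\sigma\Phi^\sigma=-\mu\,(v\cdot\nabla_v+3(\gamma-1))(\Phi^\sigma-\Phi^0)$,
\begin{equation}\label{COEF}
A^\sigma-A^0,\quad N^\sigma-N^0,\quad \sigma\partial_\sigma A^\sigma
\ =\ O(\sigma^\theta)\quad\text{in every }C^j_{loc}.
\end{equation}

\subsection{Classical solutions}

We use the standard local theory of quasilinear wave equations
\cite[Ch.~VI]{Hor}, \cite{HKM}. Smooth radial data with $u,z>0$, equal to
$(\lambda,0)$ outside a compact set, have a unique maximal smooth radial
solution. It depends continuously on the data and has finite speed of
propagation. It continues as long as its derivatives of order at most two are
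bounded and $(u,z)$ stays in a compact subset of $(0,\infty)^2$.

Applying the local existence theorem to an extension of the data, and then
finite speed of propagation, gives the following localized statement. It is
uniform in $\sigma$ by (A1) and \eqref{COEF}.
\begin{itemize}
\item[(L)] For each compact $\mathcal K\subset(0,\infty)^2$ and $M_0>0$ there are
$T_1\in(0,1]$ and a compact $\mathcal K'\subset(0,\infty)^2$ with this property.
Suppose that a smooth solution of the equation with coefficients
$A^\sigma,N^\sigma$ has, at time $t_1$ and on $\{1/2<|x|<2\}$, values
$(u,z)\in\mathcal K$ and $\|(z,z_t)\|_{H^6\times H^5}\le M_0$. Then on
$\{3/4\le|x|\le3/2\}\times[t_1,t_1+T_1]$ it agrees, as long as it exists, with a
function that is smooth on this closed set and has $(u,z)\in\mathcal K'$.
\end{itemize}

\section{Self-similar motions}\label{secprof}

Let $\mu,b$ satisfy \eqref{EXPO}. Consider a solution
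\[
\bar z(x,t)=|t|^{-\mu}\bar Z(\xi),\qquad \xi=x/|t|^b,\quad t<0,
\]
of \eqref{WAVE} with the energy $\Phi^0$. It is invariant under \eqref{SCAL}. For
radial functions we also write $\xi$ for $|\xi|$. We call $\bar Z$ a
\emph{focusing profile} if:
\begin{itemize}
\item[(P1)] $\bar Z$ is smooth and radial on $\RR^5$, $\bar Z>0$ and
$\bar Z+D\bar Z>0$.
\item[(P2)] With $c^2=A^0(\bar Z+D\bar Z,\bar Z)$ and $\mathcal M(\xi)=b\xi/c(\xi)$,
there is $\xi_s>0$ such that $\mathcal M'>0$ on $[0,\xi_s]$ and $\mathcal M>1$ on
$(\xi_s,\infty)$.
\item[(P3)] On $\{1/2\le|x|\le2\}\times[-1,0)$ the pair $(\bar z+D\bar z,\bar z)$
stays in a compact subset of $(0,\infty)^2$, and each spatial derivative of
$\bar z$ and $\bar z_t$ is bounded.
\end{itemize}

\subsection{The profile equation in tension}

Let $\gamma=-1$. Then $A^0=z^4$, $N^0=2z^3$ and $b=1-2\mu$. Set $\nu=\mu/b$, so
that $1/b=1+2\nu$, and
\[
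Y=\frac{\bar Z^4}{b^2\xi^2}=\mathcal M^{-2},\qquad P=\frac{D\bar Z}{\bar Z}.
\]
In terms of $D=\xi\,d/d\xi$ the equation for the profile is
\[
b^2(D+1+3\nu)(D+\nu)\bar Z
=\xi^{-2}\big(\bar Z^4(D^2+3D)\bar Z+2\bar Z^3(D\bar Z)^2\big).
\]
This is equivalent to
\begin{equation}\label{SYS}
DY=(4P-2)Y,\qquad (1-Y)\,DP=3YP(P+1)-(P+\nu)(P+1+3\nu).
\end{equation}
We look for $P<1/2$ as a function of $\eta=Y-1\in(-1,\infty)$. The system then
reduces to $\Res[P]=0$, where
\begin{equation}\label{ODE}
\begin{aligned}
\Res[P]&=\eta(1+\eta)(2-4P)P'-G(P)-3\eta P(P+1),\\
G(P)&=2P^2+(2-4\nu)P-\nu(1+3\nu).
\end{aligned}
\end{equation}
The center of the ball is $\eta=\infty$ and the far field is $\eta=-1$. The
difficulty is to cross the sonic point $\eta=0$ smoothly, at a root $P_0$ of $G$.

We use a parameter $n\in J=[3/\sqrt7,\,3/\sqrt5]$ and put
\[
d=10-(n-1)^2,\qquad \nu=\frac{2n}d,\qquad P_0=\frac{n(n+1)}d,\qquad B=2-4P_0 .
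\]
Direct computation gives $B=6(3-n^2)/d$ and
\[
G(P_0+p)=kBp+2p^2,\qquad k=\frac{9+n^2}{9-3n^2}.
\]
Thus $k$ increases from $2$ to $3$ as $n$ runs through $J$. Define also
\[
a=\frac{3P_0(P_0+1)}{(k-1)B}=\frac9{8d}\Big(n+4+\frac3n\Big),\qquad
\beta_2=a(6a-10P_0-1).
\]
On $J$ we have $1.133<n<1.342$ and $9.88<d<10$, and $n+3/n$ is decreasing. Hence
\begin{equation}\label{NUM}
0.226<\nu<0.272,\quad 0.24<P_0<0.32,\quad 0.72<B<1.04,\quad 0.85<a<0.9 .
\end{equation}
In particular $\beta_2>0.9\,a>a^2$. For any constant $e$, expanding \eqref{ODE}
gives
\begin{equation}\label{RESID}
\Res[P_0-a\eta-e\eta^2]
=\big((k-2)Be-\beta_2\big)\eta^2-\beta_3\eta^3-(10e^2+18ae)\eta^4-11e^2\eta^5,
\end{equation}
where $\beta_3=(16a-14P_0+1)e+7a^2$. From now on, for $2<k\le3$, we take
\begin{equation}\label{EDEF}
e=\frac{\beta_2}{(k-2)B}>\frac{a^2}B,\qquad
\Theta_1=P_0-a\eta,\qquad \Theta_2=P_0-a\eta-e\eta^2 .
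\end{equation}
By \eqref{NUM}, $\beta_3>0$ for this $e$.

\begin{lmm}[\bf The inner branch]\label{INNER}
For each $n\in J$, \eqref{ODE} has a solution $P^{in}$ on $(0,\infty)$ which is
analytic in $1/Y$ at $1/Y=0$ and vanishes there. It depends continuously on $n$,
and $0<P^{in}<P_0$. Moreover $P_0-P^{in}\le C\eta$ on $(0,1]$, uniformly in $n$.
\end{lmm}

\begin{proof}
In the variables $(1/Y,P)$, the system \eqref{SYS} has a saddle at the origin,
with eigenvalues $2$ and $-3$. Its unstable manifold is an analytic graph
$P=\nu(1+3\nu)/(5Y)+O(Y^{-2})$, depending continuously on $n$. Follow it in the
direction of decreasing $\eta$. For $\eta>0$, equation \eqref{ODE} gives $P'<0$
where $P=0$, and $P'>0$ where $P=P_0$. So the solution stays in $(0,P_0)$ and
exists on $(0,\infty)$.

The function $p=P_0-P^{in}$ satisfies, on $(0,1]$,
\[
\eta p'=\frac{kB-2p}{(1+\eta)(B+4p)}\,p+O(\eta).
\]
By \eqref{NUM} the coefficient of $p$ is at least $1/5$. Integrating from
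$\eta=1$ gives $p\le C\eta^{1/5}$. The coefficient is therefore
$k+O(\eta^{1/5})$, which exceeds $3/2$ near $0$. A second integration gives
$p\le C\eta$.
\end{proof}

\begin{lmm}[\bf Smooth crossing]\label{CROSS}
For some $n$ in the interior of $J$, the function $P^{in}$ extends analytically
across $\eta=0$. The extension satisfies
\begin{equation}\label{TAY}
P=\Theta_2+\frac{\beta_3}{(3-k)B}\,\eta^3+O(\eta^4).
\end{equation}
\end{lmm}

\begin{proof}
Write \eqref{ODE} as $\eta P'=H(\eta,P)$. The function $H$ is analytic for
$\eta>-1$, $P<1/2$, with $H(0,P_0)=0$ and $H_P(0,P_0)=k$. Let $\Theta$ be
$\Theta_1$ or $\Theta_2$. By Lemma \ref{INNER}, $p=P^{in}-\Theta$ satisfies on
$(0,1]$
\[
\eta p'=\hat k\,p-r,\qquad \hat k=k+O(\eta),\qquad
r=\frac{\Res[\Theta]}{(1+\eta)(2-4\Theta)} .
\]
With $I(\eta)=\exp\int_0^\eta(\hat k-k)\,ds/s=1+O(\eta)$, this integrates to
\begin{equation}\label{VOC}
\frac{p(\eta)}{\eta^kI(\eta)}=\frac{p(1)}{I(1)}+\int_\eta^1\frac{r(s)}{s^{k+1}I(s)}\,ds .
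\end{equation}
The error terms are uniform on $J$ for $\Theta_1$, and on compact subsets of
$\{2<k\le3\}$ for $\Theta_2$.

Take first $\Theta=\Theta_2$. By \eqref{RESID}, $r/I=-\beta_3s^3/B+O(s^4)$. Hence,
for $2<k<3$, the limit
\[
\Gamma(n)=\lim_{\eta\downarrow0}\eta^{-k}\big(P^{in}-\Theta_2\big)
\]
exists, and it is continuous in $n$ by dominated convergence. Moreover
\[
\Gamma=-\frac{\beta_3}{(3-k)B}+O(1)\to-\infty\qquad\text{as }k\uparrow3 .
\]
Next take $\Theta=\Theta_1$ and $k\le5/2$. Now $r/I=-\beta_2s^2/B+O(s^3)$, so the
right side of \eqref{VOC} is $-e(\eta^{2-k}-1)+O(1)$. Since
$P^{in}-\Theta_2=P^{in}-\Theta_1+e\eta^2$, we obtain
\[
\Gamma=e+O(1)\to+\infty\qquad\text{as }k\downarrow2 .
\]
So $\Gamma(n)=0$ for some $n$ with $2<k<3$.

Because $k$ is not a positive integer, the Briot--Bouquet theorem
\cite[Ch.~11]{Hille} gives a solution $P^{an}$ of $\eta P'=H$ that is analytic
near $0$, with $P^{an}(0)=P_0$. Comparing coefficients with \eqref{RESID} shows
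that it has the expansion \eqref{TAY}. The difference $p=P^{in}-P^{an}$ solves
$\eta p'=(k+O(\eta))p$, and $\eta^{-k}p\to\Gamma=0$. Hence $p=0$.
\end{proof}

\begin{lmm}[\bf The outer branch]\label{OUTER}
The solution of Lemma \ref{CROSS} continues to $(-1,0]$, where
$-1<P\le P_*$ with $P_*=P_0+a^2/(4e)<1/2$.
\end{lmm}

\begin{proof}
The parabola $\Theta_2$ has its maximum $P_*$ at $\eta_*=-a/(2e)$. By \eqref{NUM}
and \eqref{EDEF}, $\eta_*>-1$ and $P_*<P_0+B/4=1/2$. Let $\Theta=\Theta_2$ on
$[\eta_*,0]$ and $\Theta=P_*$ on $(-1,\eta_*]$. This is a $C^1$ function. For
$\eta_*\le\eta<0$, formula \eqref{RESID} gives
\[
|\eta|^{-3}\Res[\Theta]\ \ge\ \beta_3-(10e^2+18ae)\frac a{2e}
=(11a-14P_0+1)e-2a^2>5e-2a^2>0 .
\]
For $\eta\le\eta_*$ we have $\Res[\Theta]=-G(P_*)-3\eta P_*(P_*+1)$, which
increases as $\eta$ decreases. So $\Res[\Theta]>0$ on all of $(-1,0)$.

By \eqref{TAY}, $P<\Theta$ just to the left of $0$. At a first point of contact,
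moving to the left, we would have $P'\le\Theta'$. But at such a point
\[
\eta(1+\eta)(2-4\Theta)(\Theta'-P')=\Res[\Theta]>0,
\]
which forces $\Theta'<P'$. Thus $P<\Theta\le P_*$. Where $P=-1$, equation
\eqref{ODE} reads $6\eta(1+\eta)P'=3\nu(1-\nu)$, so $P'<0$. Hence the value $-1$
is not reached either. The equation is regular in the region $-1<\eta<0$,
$-1\le P\le P_*$, and the solution continues to all of $(-1,0]$.
\end{proof}

\begin{thm}[\bf A dilating profile]\label{PROF}
For $\gamma=-1$ there is a focusing profile with $0.155<\mu<0.177$.
\end{thm}

\begin{proof}
The three lemmas give an analytic function $P(Y)$ on $(0,\infty)$, with
$-1<P\le P_*<1/2$. Solve $DY=(4P(Y)-2)Y$. Then $Y$ decreases from $\infty$ to $0$
as $\xi$ runs over $(0,\infty)$. Set $\bar Z=(b^2\xi^2Y)^{1/4}$. Then
$D\bar Z=P\bar Z$ and \eqref{SYS} holds. The range of $\mu=\nu/(1+2\nu)$ comes
from \eqref{NUM}.

Near $\xi=0$ we have $D(1/Y)=(2-4P)/Y$, with $P$ analytic in $1/Y$ and vanishing
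at $0$. So $1/Y$ is an analytic function of $\xi^2$ with a simple zero, and
$\bar Z$ is analytic in $\xi^2$ and positive. Together with $P>-1$, this gives
(P1). Since $\mathcal M=Y^{-1/2}$ satisfies $D\mathcal M=(1-2P)\mathcal M$ and
$\mathcal M'(0)=b/c(0)>0$, property (P2) holds with $Y(\xi_s)=1$.

As $\xi\to\infty$, $Y$ decays exponentially in $\log\xi$, and
\[
D(P+\nu)=-(P+1+3\nu)(P+\nu)+O(Y),\qquad P+1+3\nu\ge3\nu .
\]
So $P+\nu$ decays exponentially in $\log\xi$ as well. Put $X=Y^{1/2}$ and
$Q=(P+\nu)/X$. By \eqref{SYS},
\[
DX=(2P-1)X,\qquad (1-X^2)\,DQ=X\big(3P(P+1)-3Q^2+X(2P-1)Q\big).
\]
Since $XQ^2=(P+\nu)Q$, Gronwall's inequality shows that $Q$ is bounded. The
resulting equation for $dQ/dX$, with $P=XQ-\nu$, is regular at $X=0$. Hence $P$
is analytic in $X$ at $0$. From $DX=-X/b+O(X^2)$ it follows that $X$ is an
analytic function of $\xi^{-1/b}$ with a simple zero. Therefore
\[
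\bar z=R^{-\nu}\,\mathcal Z\big(|t|R^{-1/b}\big),
\]
with $\mathcal Z$ analytic at $0$ and $\mathcal Z(0)>0$. As $1+P\to1-\nu>0$, this
proves (P3).
\end{proof}

\subsection{Profiles in compression}

We use the following result of \cite{M1}; see also the summaries in
\cite{M2,CGSS}. For every $\gamma>1$ outside a countable set there are $r>1$ and
a smooth radial solution of the Euler equations on $\RR^3\times(-\infty,0)$, with
pressure $\rho^\gamma/\gamma$, whose radial velocity and sound speed are
\[
r^{-1}|t|^{1/r-1}\,U(\zeta),\qquad r^{-1}|t|^{1/r-1}\,\Sigma(\zeta),\qquad
\zeta=|y|/|t|^{1/r}.
\]
The function $\zeta+U-\Sigma$ has exactly one zero $\zeta_s$, and
\begin{equation}\label{MRRS}
\begin{gathered}
1+U'>|\Sigma'|\quad\text{on }[0,\zeta_s],\\
\Sigma\asymp(1+\zeta)^{1-r},\qquad
|U^{(j)}|+|\Sigma^{(j)}|\le C_j(1+\zeta)^{1-r-j}\quad(j\ge0).
\end{gathered}
\end{equation}

\begin{lmm}\label{COMP}
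For each such $\gamma$ there is a focusing profile, with $\mu<0$.
\end{lmm}

\begin{proof}
Let $\mu=-2(r-1)/(3r(\gamma-1))$ and $b=1/r+\mu$. The density is $|t|^{3\mu}$
times a function of $\zeta$. The continuity equation at the origin gives
$U'(0)=r\mu$, so $rb=1+U'(0)>0$, and \eqref{EXPO} holds. By \eqref{MRRS},
$\rho\asymp(|y|+|t|^{1/r})^{3r\mu}$, where $3r\mu>-3$. Define $w(R,t)$ by
\[
\int_0^{w}\rho(s,t)\,s^2\,ds=R^3/3 .
\]
Then $w_t$ is the fluid velocity at $w$, $w_R(w/R)^2=1/\rho$, and $w$ solves
\eqref{RAD} with the energy $\Phi^0$. It has the form $w=|t|^{1/r}\zeta(\xi)$,
with $\zeta(\cdot)$ smooth and odd and $\zeta'>0$. So $\bar Z=\zeta(\xi)/\xi$
satisfies (P1).

The formula for $w_t$ reads $rb\,\xi\zeta'=\zeta+U$. The Lagrangian wave speed is
the sound speed divided by $w_R$, so $c=\Sigma/(r\zeta')$. Hence
$\mathcal M=(\zeta+U)/\Sigma$. This exceeds $1$ for $\zeta>\zeta_s$. On
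$[0,\zeta_s]$ we have $0\le\zeta+U\le\Sigma$, and so
$(1+U')\Sigma-(\zeta+U)\Sigma'>0$. This is (P2).

For $1/2\le R\le2$ and $-1\le t<0$, the bounds on $\rho$ keep $w$ in a compact
subset of $(0,\infty)$. There $\rho$, $1/\rho$ and the velocity have bounded
spatial derivatives, by \eqref{MRRS}. Now (P3) follows from
$w_R=R^2/(w^2\rho)$.
\end{proof}

\section{Estimates in similarity variables}\label{secest}

From now on $\Phi$ satisfies (A1)--(A2) and $\bar Z$ is a focusing profile for
the same $\gamma$. Choose $\mathcal K$ and $M_0$ in (L) so that they accommodate
$\bar z$ at all times $t\in[-1,0)$, with room to spare; this is possible by (P3).
Then fix $L>\xi_s$ with
\begin{equation}\label{LDEF}
(2/L)^{1/b}\le T_1 .
\end{equation}

For a solution $z$ of \eqref{WAVE} starting at time $-t_0<0$, put
\[
t=-t_0e^{-\tau},\qquad Z(\xi,\tau)=|t|^\mu z(|t|^b\xi,t),\qquad
V(\xi,\tau)=|t|^{1+\mu}z_t(|t|^b\xi,t).
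\]
Let $\bar V=(\mu+bD)\bar Z$ and $\Psi=(f,g)=(Z-\bar Z,V-\bar V)$. Let $X^m$ be the
space of radial pairs in $H^{m+1}(B_L)\times H^m(B_L)$, where $B_L\subset\RR^5$,
and denote its norm by $\|\cdot\|_m$. We have
\begin{equation}\label{PERT}
\begin{aligned}
f_\tau&=-bDf-\mu f+g,\\
g_\tau&=-bDg-(1+\mu)g+(c^2+\alpha)\Delta f+\ell\cdot\nabla f+\ell_0f+\mathcal Q .
\end{aligned}
\end{equation}
Here $\alpha=A^{|t|}(Z+DZ,Z)-c^2$. The expression $\ell\cdot\nabla f+\ell_0f$ is
the linearization at $\bar Z$ of $A^0\Delta\bar Z+N^0|\nabla Z|^2$, and its
coefficients are smooth and independent of $\tau$. The remainder $\mathcal Q$
involves only $f$ and $\nabla f$.

Put $\eps(\tau)=|t|^\theta$. For $m\ge6$, $H^m(B_L)$ is an algebra. So
\eqref{COEF} and Taylor's formula give, when $\|\Psi\|_m+\eps$ is small,
\begin{equation}\label{REM}
\|\alpha\|_{H^m}+\|\alpha_\tau\|_{L^\infty}\le C_m(\|\Psi\|_m+\eps),\qquad
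\|\mathcal Q\|_{H^m}\le C_m(\|\Psi\|_m^2+\eps).
\end{equation}
By the \emph{linear system} we mean \eqref{PERT} with $\alpha=\mathcal Q=0$.

\begin{lmm}[\bf Damping of high derivatives]\label{DAMP}
There is $m_0\ge6$ such that for every even $m\ge m_0$ there are $\delta_m,C>0$
with the following property. If $\Psi$ is a smooth radial solution of
\eqref{PERT} on $\overline{B_L}\times[0,\tau]$ with $\|\Psi\|_m+\eps\le\delta_m$,
then
\begin{equation}\label{HIGH}
\|\Psi(\tau)\|_m^2\le Ce^{-2\tau}\|\Psi(0)\|_m^2+C\|\Psi(\tau)\|_0^2
+C\int_0^\tau e^{-2(\tau-s)}\big(\|\Psi(s)\|_0^2+\eps(s)^2\big)\,ds .
\end{equation}
For the linear system this holds with $\eps=0$ and without smallness.
\end{lmm}

\begin{proof}
{\it Step 1. Commutation.} Let $\LL=c^2\Delta$. From $\Delta D=D\Delta+2\Delta$ we
get
\[
\LL\,(bD)=(bD)\,\LL+2\chi\LL,\qquad \chi=b\,(1-Dc/c)=c\,\mathcal M' .
\]
Hence $\LL^{m/2}(bD)-(bD+m\chi)\LL^{m/2}$ has order at most $m-1$. Put
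$f_m=\LL^{m/2}f$, $g_m=\LL^{m/2}g$ and $\hat c^2=c^2+\alpha$. Applying
$\nabla\LL^{m/2}$ and $\LL^{m/2}$ to the two equations in \eqref{PERT} gives
\begin{align*}
(\partial_\tau+bD)\nabla f_m&=-(b+\mu+m\chi)\nabla f_m+\nabla g_m+R_1,\\
(\partial_\tau+bD)g_m&=-(1+\mu+m\chi)g_m+\hat c^2\Delta f_m+\ell\cdot\nabla f_m+R_2 .
\end{align*}
The only top-order nonlinear term is $\alpha\Delta f=\alpha c^{-2}\LL f$. It
contributes $\alpha\Delta f_m$ and a commutator, and the $L^2$ norm of the latter
is at most $C_m\|\alpha\|_{H^m}\|f\|_{H^{m+1}}$. So by \eqref{REM},
\[
\|R_1\|_{L^2}+\|R_2\|_{L^2}\le C_m\big(\|\Psi\|_{m-1}+\|\Psi\|_m^2+\eps\big).
\]

{\it Step 2. The energy.} Let $\mathcal E=\hat c^2|\nabla f_m|^2+g_m^2$ and
$\mathbf J=b\,\xi\,\mathcal E-2\hat c^2g_m\nabla f_m$. Take $\delta_m$ so small
that $|\alpha|\le c^2/2$ and $|\nabla\alpha|+|\alpha_\tau|\le1$. Then
\[
\mathcal E_\tau+\operatorname{div}\mathbf J
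\le(C_0-2m\chi)\,\mathcal E+C_0\big(|R_1|+|R_2|\big)\mathcal E^{1/2},
\qquad
\mathbf J\cdot\frac{\xi}{|\xi|}\ge(b|\xi|-\hat c)\,\mathcal E,
\]
where $C_0$ \emph{does not depend on $m$}.

By (P2) there are $\xi_s<\xi_1<\xi_2<L$ with $\chi>0$ on $[0,\xi_2]$. For small
$\delta_m$, the quantity $b|\xi|-\hat c$ has a positive lower bound on
$[\xi_1,L]$. In particular the flux through $\partial B_L$ is nonnegative. Let
$\phi$ be smooth and nondecreasing, with $\phi=0$ on $[0,\xi_1]$ and $\phi'=1$ on
$[\xi_2,L]$. Choose $m_0$ with $2m_0\chi\ge C_0+4$ on $[0,\xi_2]$. Given
$m\ge m_0$, choose $K$ so large that
\[
C_0-2m\chi-K\phi'\,(b|\xi|-\hat c)\le-4\qquad\text{on }B_L .
\]
Then $E=\int_{B_L}e^{-K\phi}\,\mathcal E\,d\xi$ satisfies
\begin{equation}\label{EINEQ}
E'\le-4E+C_mE^{1/2}\big(\|\Psi\|_{m-1}+\|\Psi\|_m^2+\eps\big).
\end{equation}

{\it Step 3. Conclusion.} For radial $f$ we have
$\|f\|_{H^{j+2}(B_L)}\le C_j(\|\Delta f\|_{H^j(B_L)}+\|f\|_{L^2(B_L)})$. This is
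interior elliptic regularity near the origin, and an estimate for an ordinary
differential operator elsewhere. Iterating and interpolating,
\[
C_m^{-1}E^{1/2}\le\|\Psi\|_m\le C_m\big(E^{1/2}+\|\Psi\|_0\big).
\]
Now interpolate $\|\Psi\|_{m-1}$ between $\|\Psi\|_m$ and $\|\Psi\|_0$ in
\eqref{EINEQ}, and decrease $\delta_m$. We get
$E'\le-2E+C(\|\Psi\|_0^2+\eps^2)$, which implies \eqref{HIGH}.
\end{proof}

The linear system is a linear wave equation with smooth coefficients. We solve it
on $B_L$ by extending the data, and the coefficients, to $\RR^5$. Since
$bL>c(L)$, the energy $\int_{B_L}(c^2|\nabla f|^2+g^2+f^2)$ has nonnegative flux
through $\partial B_L$. So the solution in $B_L$ does not depend on the
extensions, and it defines a semigroup $S(\tau)$ with
$\|S(\tau)\Psi\|_0\le Ce^{C\tau}\|\Psi\|_0$.

\begin{lmm}[\bf Finitely many unstable modes]\label{SPLIT}
For even $m\ge m_0$, $S(\tau)$ is a strongly continuous semigroup on $X^m$. There
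is a bounded projection $\Pi$ of finite rank, commuting with $S(\tau)$, such that
the generator has only eigenvalues with nonnegative real part on $X_u=\Pi X^m$,
and $\|S(\tau)(1-\Pi)\|\le Ce^{-\omega_0\tau}$ for some $\omega_0>0$.
\end{lmm}

\begin{proof}
Lemma \ref{DAMP} and the density of smooth radial pairs give
\[
\|S(\tau)\Psi\|_m\le Ce^{-\tau}\|\Psi\|_m+Ce^{C\tau}\|\Psi\|_0 ,
\]
and with it strong continuity. The unit ball of $X^m$ is precompact in $X^0$.
Therefore its image under $S(\tau)$ is covered by finitely many sets of diameter
at most $3Ce^{-\tau}$. By Nussbaum's formula \cite{Nus}, the essential spectral
radius of $S(1)$ is at most $e^{-1}$. The semigroup is thus quasi-compact, and
the assertion is the spectral decomposition of such semigroups
\cite[Sec.~V.3]{EN}.
\end{proof}

\section{Continuation outside the cone}\label{secout}

We now choose the initial data. Fix $\lambda>0$. By (P3) and scaling,
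$R\bar z\le CR^{1-\mu/b}$ for $|t|\le R^{1/b}$. Since $\mu<b$, there is $R_0<1/4$
such that $R\bar z<\lambda/4$ for $R_0\le R\le2R_0$ and $|t|\le R_0^{1/b}$. Let
$w_*$ be smooth on $[R_0,\infty)$, with $w_*\ge\lambda/4$, $w_*'>0$, and
$w_*=\lambda R$ for $R\ge1/2$. Let $\vartheta(R)$ be smooth and nondecreasing,
equal to $0$ for $R\le R_0$ and to $1$ for $R\ge2R_0$.

Given a radial pair $\Psi_0=(f_0,g_0)\in C_c^\infty(B_{2L})^2$, and $t_0$ with
$2Lt_0^b\le R_0/4$, we prescribe at $t=-t_0$
\begin{equation}\label{DATA}
z=(1-\vartheta)\bar z+\vartheta\,\frac{w_*}R+t_0^{-\mu}f_0\Big(\frac x{t_0^b}\Big),
\qquad
z_t=(1-\vartheta)\bar z_t+t_0^{-1-\mu}g_0\Big(\frac x{t_0^b}\Big).
\end{equation}
Then $\Psi(0)=\Psi_0$ on $B_L$. Since $w_*>R\bar z$ on the support of
$\vartheta'$, these data have $u,z>0$ when $\Psi_0$ is small.

\begin{lmm}[\bf Continuation]\label{CONT}
There is $\delta_*>0$ such that the following holds for all small $t_0$. Suppose
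that $\|\Psi_0\|_{H^7\times H^6}\le\delta_*$, that the solution with data
\eqref{DATA} exists on $[-t_0,t_*)$ with $t_*\le0$, and that
$\|\Psi\|_6\le\delta_*$ there. Then $z=\lambda$ for $R\ge3/4$, and
\begin{equation}\label{TWO}
u\asymp z\asymp\big(R+|t|^b\big)^{-\mu/b}\qquad\text{for }R\le1 .
\end{equation}
If $t_*<0$, the solution continues beyond $t_*$. If $t_*=0$, it is smooth up to
$t=0$ away from $x=0$.
\end{lmm}

\begin{proof}
The first assertion follows from the finite speed of propagation at the constant
state, since $t_0$ is small. In the cone $R\le L|t|^b$, the bound on $\Psi$ gives
\eqref{TWO}. If $t_*<0$, it also bounds the derivatives of $z$ of order at most
two there.

Consider a radius $\varrho$ with $\frac L2|t_*|^b<\varrho\le R_0/2$. Put
\[
\sigma=\varrho^{1/b},\qquad t_1=\max\{-t_0,\,-(2\varrho/L)^{1/b}\}<t_* .
\]
We apply (L) to $z^\sigma$ at the time $t_1/\sigma$. By \eqref{LDEF},
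$|t_1|/\sigma\le T_1$. We claim that on the annulus $\{1/2<|x|<2\}$ the data of
$z^\sigma$ at that time differ from those of $\bar z$ by at most $C_L\delta_*$ in
$H^6\times H^5$. If $t_1>-t_0$, the annulus corresponds to $L/4<|\xi|<L$, and the
claim follows from the bound on $\Psi$. If $t_1=-t_0$, it follows from
\eqref{DATA}, because $\vartheta=0$ on the annulus and $\Psi_0$ contributes only
when $L/2\le\varrho/t_0^b\le4L$.

For small $\delta_*$, (L) therefore applies with the chosen $\mathcal K$ and
$M_0$. It shows that near $R=\varrho$ the solution is smooth up to time $t_*$, and
that $\varrho^{\mu/b}(u,z)\in\mathcal K'$ for $t_1\le t<t_*$. For
$R_0/2\le\varrho\le1$, the data \eqref{DATA} near $R=\varrho$ have bounds that do
not depend on $t_0$. So (L), with other constants, gives the same conclusion once
$t_0$ is small. These regions and the cone cover
$\{R\le1\}\times[-t_0,t_*)$. The lemma follows from the continuation criterion.
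\end{proof}

\section{Blow-up and vanishing of the Jacobian}\label{secmain}

\begin{thm}[\bf Persistence]\label{PERS}
Let $\Phi$ satisfy \emph{(A1)--(A2)}, and suppose that a focusing profile with
exponents $\mu,b$ exists for the same $\gamma$. For every $\lambda>0$ and
$\eps_*>0$ there are $T\in(0,\eps_*)$ and a radial solution $y=w\,x/R$ of
\eqref{RAD} with these properties:
\begin{itemize}
\item[(i)] $y$ is $C^\infty$ on $(\overline\B\times[0,T])\setminus\{(0,T)\}$, and
$y=\lambda x$ near $\partial\B$ and for $|x|\ge\eps_*$. Its initial energy is
within $\eps_*$ of that of the rest state $\lambda x$.
\item[(ii)] $w_R\asymp w/R\asymp\big(R+(T-t)^b\big)^{-\mu/b}$. In particular
\eqref{RATE} holds.
\item[(iii)] $(T-t)^\mu\,\nabla y(0,t)\to z_*\mathbf I$ as $t\uparrow T$, for some
$z_*>0$.
\end{itemize}
\end{thm}

\begin{proof}
{\it Step 1. A finite-dimensional family of data.} Fix an even $m\ge m_0+2$, and
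apply Lemma \ref{SPLIT} in $X^{m-2}$. Choose $\omega\in(0,1/2]$ with
$2\omega\le\theta$ and $3\omega\le\omega_0$. Let $\mathcal G$ be the generator on
$X_u$. Give $X_u$ an inner product such that
$\langle\mathcal Gq,q\rangle\ge-\frac\omega2|q|^2$.

Smooth radial pairs are dense in $X^{m-2}$, and $X_u$ has finite dimension. So
there is a linear map $\iota$ from $X_u$ to radial pairs in $C_c^\infty(B_{2L})^2$
with $\Pi(\iota p|_{B_L})=p$. Let $\delta>0$ be small, and take $t_0$ as in Lemma
\ref{CONT} with $t_0^\theta\le\delta^2$. For $p\in X_u$ with $|p|\le\delta$, solve
\eqref{WAVE} with the data \eqref{DATA} and $\Psi_0=\iota p$. Put
$q(\tau)=\Pi\Psi(\tau)$. Let $\tau_*(p)$ be the supremum of those $\tau_1$ for
which the solution exists on $[0,\tau_1]$ and satisfies
\begin{equation}\label{TRAP}
|q(\tau)|\le\delta e^{-\omega\tau},\qquad 0\le\tau\le\tau_1 .
\end{equation}

{\it Step 2. The unstable modes control the solution.} We claim that there is $M$
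such that, for all small $\delta$,
\begin{equation}\label{BOOT}
\|\Psi(\tau)\|_m\le M\delta e^{-\omega\tau}\qquad\text{as long as \eqref{TRAP} holds.}
\end{equation}
Suppose that \eqref{TRAP} and \eqref{BOOT} hold on some interval. By \eqref{REM},
the term $\mathcal F=(0,\alpha\Delta f+\mathcal Q)$ by which \eqref{PERT} differs
from the linear system satisfies
\begin{equation}\label{FORC}
\|\mathcal F\|_{m-2}\le C(M^2+1)\,\delta^2e^{-2\omega\tau}.
\end{equation}
Take $\delta\le(M^2+1)^{-1}$. Duhamel's formula and Lemma \ref{SPLIT} then give
$\|(1-\Pi)\Psi\|_{m-2}\le C\delta e^{-2\omega\tau}$. With \eqref{TRAP} this yields
$\|\Psi\|_0\le C\delta e^{-\omega\tau}$. If also $M\delta+\delta^2\le\delta_m$,
Lemma \ref{DAMP} gives $\|\Psi\|_m\le C_1\delta e^{-\omega\tau}$. The constant
$C_1$ does not depend on $M$, and we may assume $\|\Psi(0)\|_m\le C_1\delta$. The
claim follows by continuity, with $M=2C_1$.

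{\it Step 3. Choice of $p$.} Suppose that $\tau_*(p)<\infty$ for every $p$. For
small $\delta$, \eqref{BOOT} and Lemma \ref{CONT} show that the solution continues
beyond $\tau_*$. Hence $|q(\tau_*)|=\delta e^{-\omega\tau_*}$. At any time at which
equality holds in \eqref{TRAP}, the equation $q'=\mathcal Gq+\Pi\mathcal F$ and
\eqref{FORC} give
\[
\frac d{d\tau}\big(e^{2\omega\tau}|q|^2\big)\ge\omega\delta^2-C(M^2+1)\delta^3>0
\]
for small $\delta$. So the exit is transversal. By continuous dependence on the
data, $\tau_*$ is continuous in $p$, and it vanishes when $|p|=\delta$. The map
$p\mapsto e^{\omega\tau_*}q(\tau_*)$ is then a continuous retraction of a closed
ball onto its boundary. This contradicts Brouwer's theorem. Thus
$\tau_*(p)=\infty$ for some $p$.

{\it Step 4. Conclusion.} For this $p$ the solution exists on $[-t_0,0)$ and
$\|\Psi(\tau)\|_m\to0$. Hence $|t|^\mu z(0,t)\to\bar Z(0)>0$. After a shift of
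time, with $T=t_0$, this is (iii). Lemma \ref{CONT} gives (ii), the smoothness in
(i), and $y=\lambda x$ for $|x|\ge3/4$. Finally, \eqref{RAD} is invariant under
$w\mapsto s\,w(R/s,t/s)$. This multiplies the support of $y-\lambda x$ and the
time $T$ by $s$, and the excess energy by $s^3$. A small $s$ completes (i).
\end{proof}

\begin{thm}[\bf Infinite dilatation]\label{DIL}
Let $\Phi$ satisfy \emph{(A1)--(A2)} with $\gamma=-1$, as do \eqref{CGE} and, for
$p<6$ and $q<3$, \eqref{EX}. For every $\lambda>0$ there are smooth radial motions
with the properties \emph{(i)--(iii)}, where $0.155<\mu<0.177$ and $b=1-2\mu$. In
particular $\det\nabla y(0,t)\to\infty$ as $t\uparrow T$.
\end{thm}

\begin{proof}
Combine Theorems \ref{PROF} and \ref{PERS}.
\end{proof}

\begin{thm}[\bf Vanishing Jacobian]\label{VAN}
For every $\gamma>1$ outside a countable set, let $\Phi$ satisfy
\emph{(A1)--(A2)}, as does \eqref{EX} with $s=\gamma-1$. For every $\lambda>0$
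there are smooth radial motions with the properties \emph{(i)--(iii)}, where
$\mu<0$. In particular $\det\nabla y(0,t)\to0$ as $t\uparrow T$.
\end{thm}

\begin{proof}
Combine Lemma \ref{COMP} and Theorem \ref{PERS}.
\end{proof}

\begin{Remark}
Theorem \ref{DIL} applies to $\Phi=\Phi^0$ itself. It gives a radial flow of the
Chaplygin gas, with pressure $-1/\rho$, whose initial density is smooth, positive
and constant outside a ball. The flow stays smooth until the density vanishes at
one point. By contrast, small radial perturbations of a constant state of this
gas remain smooth for all time \cite{God}.
\end{Remark}

\begin{Remark}
Upper and lower bounds on the Jacobian $\partial(w^3)/\partial(R^3)$ pass to
pointwise limits of $w$. So for the data constructed here, no scheme that
converges to the classical solution on $[0,T)$ can keep the Jacobian in a compact
subset of $(0,\infty)$ uniformly in the time step. This applies however strong
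the power-law barrier in $h$ is. A global theory of \eqref{RAD} that includes the
center has to allow unbounded strains and Jacobians that approach zero.
\end{Remark}

\begin{Remark}
We do not prove the convergence of the scheme of \cite{MT}, and we do not continue
our solutions beyond $T$. In particular we do not know whether a cavity opens
after the singularity of Theorem \ref{DIL}. The initial strains are large near the
center, and finitely many parameters of the data are tuned, so no claim of
genericity is made. In tension, only quadratic growth in $\det F$ is covered.
Other exponents would need other profiles.
\end{Remark}

\end{document}
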